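\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb, times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Skel}{Skel}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Id}{Id}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ftwo}{\mathbb{F}_{2}}
\newcommand{\torus}{\mathbb{T}}
\newcommand{\disk}{\mathbb{D}}
\newcommand{\Mxi}{(M,\xi)}
\newcommand{\Sdom}{(\Sigma,\beta)}
\newcommand{\Qbar}{\overline{Q}}
\newcommand{\Yhat}{\widehat{Y}}
\newcommand{\be}{\begin{enumerate}}
\newcommand{\ee}{\end{enumerate}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
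\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}

\begin{document}

\title{Lagrangian spirals and non-Weinstein connect sum cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Liouville connect sum along a hypersurface $\Sigma$ comes with an exact symplectic cobordism, which Avdek showed to be Weinstein whenever $\Sigma$ is. We prove that it is not enough for $\Sigma$ to have the topology of a Weinstein domain. For every $n\geq 2$ we construct a contractible $2n$-dimensional Liouville domain, diffeomorphic to a Weinstein domain and for $n\geq 3$ to a ball, which has connect sum cobordisms that are not Weinstein. The domain itself does not embed symplectically in any Weinstein manifold of the same dimension. This answers negatively, in every dimension $2n\geq 4$, the question of whether a Liouville domain of half-dimensional homotopy type must be homotopic to a Weinstein domain. The obstruction is a \emph{Lagrangian spiral}: a Lagrangian which winds onto a closed exact Lagrangian and is periodic under the Liouville flow.
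\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preliminaries}\label{Sec:Preliminaries}

An \emph{exact cobordism} is a compact manifold $W$ with a $1$-form $\lambda$ such that $d\lambda$ is symplectic and the \emph{Liouville vector field} $Z$, defined by $d\lambda(Z,\ast)=\lambda$, is transverse to $\partial W$. The \emph{concave} boundary is the part of $\partial W$ where $Z$ points inward, and the rest is \emph{convex}. When the concave boundary is empty, $W$ is a \emph{Liouville domain}. The cobordism is \emph{Weinstein} if $Z$ is gradient-like for a Morse function having the two parts of the boundary as regular level sets. Two exact cobordisms are \emph{homotopic} if they are joined by a smooth family of exact cobordisms.

We write $\widehat{W}$ for the completion of $W$ along both parts of its boundary. An \emph{exact embedding} of a Liouville domain $(X,\lambda_{X})$ into $W$ is a codimension zero embedding $e:X\rightarrow\widehat{W}$ for which $e^{*}\lambda-\lambda_{X}$ is exact. By the arguments of Gray and Moser, homotopic cobordisms have contactomorphic boundaries and exact symplectomorphic completions; see \cite[Chapter 11]{CE}. So the existence of an exact embedding depends only on the homotopy class of $W$.

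A $2n$-dimensional Weinstein domain is built from handles of index at most $n$. Liouville domains which violate this condition have been known since the work of McDuff \cite{McDuff}. It has been an open problem whether there is any other obstruction; see \cite[Question 1.2]{BC} and, for a recent account, \cite{Hozoori:Plugs}.

\begin{q}\label{Q:LW}
If a $2n$-dimensional Liouville domain has the homotopy type of an $n$-dimensional CW complex, must it be homotopic to a Weinstein domain?
\end{q}

\subsection{The Liouville connect sum and its cobordism}

Let $\Mxi$ be a closed contact manifold of dimension $2n+1$ and let $\Sdom$ be a Liouville domain of dimension $2n$. Following Avdek \cite{Avdek}, an embedding $i:\Sigma\rightarrow M$ is a \emph{Liouville embedding}, and its image a \emph{Liouville hypersurface}, if $i^{*}\alpha=\beta$ for some contact form $\alpha$. Given two such embeddings with disjoint images, one removes standard neighborhoods of the images and glues the resulting boundaries together. This is the \emph{Liouville connect sum} $\#_{\Sdom}\Mxi$.

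\begin{thm}[{\cite[Theorem 1.8]{Avdek}}]\label{Thm:Avdek}
Attaching a symplectic handle $[-1,1]\times\mathcal{N}(\Sigma)$, where $\mathcal{N}(\Sigma)$ is $[-\epsilon,\epsilon]\times\Sigma$ with its corners rounded, gives an exact cobordism $(W,\lambda)$ with concave boundary $\Mxi$ and convex boundary $\#_{\Sdom}\Mxi$. If $\Sdom$ is Weinstein, then so is $(W,\lambda)$.
\end{thm}

A $k$-handle of $\Sigma$ contributes a $(k+1)$-handle to $W$. Hence there is no topological obstruction to $W$ being Weinstein once $\Sigma$ has only handles of index at most $n$. The non-Weinstein cobordisms of \cite[Section 8.6]{Avdek} use hypersurfaces with homology above the middle dimension. One would therefore like to know whether the last statement of Theorem \ref{Thm:Avdek} needs only a topological hypothesis on $\Sigma$. This is so for $n=1$, because Liouville surfaces are Weinstein up to homotopy. Our main result is that it fails in every other dimension.

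By a \emph{push-off} of a Liouville hypersurface we mean its image under a short time flow of the Reeb field of $\alpha$.

\begin{thm}\label{Thm:Main}
For every $n\geq 2$ there is a $2n$-dimensional Liouville domain $\Sdom$ with the following properties.
\be
\item $\Sigma$ is contractible and is orientation-preservingly diffeomorphic to a Weinstein domain. If $n\geq 3$, it is diffeomorphic to the ball $\disk^{2n}$.
\item $\Sdom$ has no exact embedding into a Weinstein cobordism whose concave boundary is empty or exactly fillable. The same holds for $\Sigma\times\disk^{*}B$, for every closed manifold $B$.
\item Let $\Mxi$ be any exactly fillable contact manifold containing $\Sdom$ as a Liouville hypersurface, for instance $\partial(\Sigma\times\disk^{2})$. Then the cobordism $(W,\lambda)$ of Theorem \ref{Thm:Avdek}, formed from $\Sigma$ and a push-off, is not homotopic to a Weinstein cobordism.
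\ee
\end{thm}

For $n\geq 3$, the cobordism in (3) is smoothly a single $1$-handle. The ball cannot be used when $n=2$: by theorems of Eliashberg and Gromov, the completion of any Liouville form on $\disk^{4}$ is symplectomorphic to the standard $\R^{4}$ \cite[Chapter 16]{CE}.

\subsection{Outline of the main construction}

We write $Z^{s}$ for the time $s$ flow of a Liouville vector field $Z$. Suppose that $\pi:\Qbar\rightarrow Q$ is a connected infinite cyclic cover of a closed manifold, with generating deck transformation $\gamma$. A \emph{half} of $\Qbar$ is a set $\Qbar_{+}=\{\tau\geq 0\}$, where $\tau:\Qbar\rightarrow\R$ is smooth, $0$ is a regular value, and $\tau\circ\gamma=\tau+1$.

\begin{defn}\label{Def:Spiral}
A \emph{Lagrangian spiral} in a Liouville domain $(X,\lambda)$ consists of a closed Lagrangian $Q\subset\Int X$ on which $Z$ vanishes, a cover $\pi:\Qbar\rightarrow Q$ as above, and a Lagrangian immersion $\iota:F\rightarrow\Int X$ of a manifold without boundary. Writing $\iota_{s}=Z^{-s}\circ\iota$, we require the following.
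\be
\item[(S1)] $F$ is obtained by gluing a compact manifold to a half $\Qbar_{+}$ along its boundary. The form $\iota^{*}\lambda$ is exact on $\Qbar_{+}$, and $\iota\circ\gamma^{j}\rightarrow\pi$ in $C^{\infty}_{loc}$ as $j\rightarrow\infty$.
\item[(S2)] There are $T>0$ and a diffeomorphism $\phi$ of $F$, equal to $\gamma$ on $\Qbar_{+}$, such that $\iota_{T}=\iota\circ\phi$.
\item[(S3)] There is a covering space $\overline{X}\rightarrow X$ to which each $\iota_{s}$, $0\leq s\leq T$, has a lift $\overline{\iota}_{s}$ satisfying $\iota_{s}^{*}\lambda=\overline{\iota}_{s}^{*}\sigma_{s}$. Here $\sigma_{s}$ is a closed $1$-form on $\overline{X}$ which is bounded on the $1$-neighborhood of $\overline{\iota}_{s}(F)$, for a metric lifted from $X$.
\ee
A Liouville domain \emph{contains a spiral} if one of its Liouville subdomains has one.
\end{defn}

Condition (S3) serves only to exclude holomorphic disks. Theorem \ref{Thm:Main} is derived from the next two results.

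\begin{thm}\label{Thm:Obstruction}
A Liouville domain which contains a spiral has no exact embedding into a Weinstein cobordism whose concave boundary is empty or exactly fillable.
\end{thm}

\begin{thm}\label{Thm:Example}
Let $N$ be the exterior of the figure-eight knot. Then $N\times[-1,1]$, with its corners rounded, has a Liouville form for which it contains a spiral.
\end{thm}

The idea behind Theorem \ref{Thm:Obstruction} is as follows. Give $Q$ the generic local system associated to $\Qbar$. In a Weinstein domain, some cocore $L$ has non-zero Floer homology with it. Each turn of the spiral then contributes long bars to the Floer barcode of $L$ and $F$. Flowing backward for time $T$ returns $F$ to itself with one additional turn. But this flow shrinks all areas and moves $L$ by a Hamiltonian isotopy, so it cannot create long bars.

\subsection{Applications}

Parts (1) and (2) of Theorem \ref{Thm:Main} answer Question \ref{Q:LW} negatively for all $n\geq 2$. Above dimension four, counterexamples occur in every formal class.

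\begin{cor}\label{Cor:EveryClass}
Let $(P,\lambda)$ be a Weinstein domain of dimension $2n\geq 6$. Then $P$ has a Liouville form $\beta$, with $d\beta$ homotopic to $d\lambda$ through non-degenerate $2$-forms, for which parts (2) and (3) of Theorem \ref{Thm:Main} hold.
\end{cor}

\begin{cor}\label{Cor:Euclidean}
For $n\geq 3$, there is a complete Liouville structure of finite type on $\R^{2n}$ which has no symplectic embedding into any $2n$-dimensional Weinstein manifold, of finite or infinite type.
\end{cor}

Our obstruction concerns cobordisms and not their boundaries. In particular, we do not settle the following.

\begin{q}
In Theorem \ref{Thm:Main}, is $\partial\Sigma$ Weinstein fillable? Is there some other cobordism from $\Mxi$ to $\#_{\Sdom}\Mxi$ which is Weinstein?
\end{q}

\subsection{Earlier work}

The non-Weinstein Liouville domains of McDuff \cite{McDuff}, Geiges \cite{Geiges}, Mitsumatsu \cite{Mitsumatsu}, Massot--Niederkr\"{u}ger--Wendl \cite{MNW} and Huang \cite{Huang} are all detected by their topology. Multiplying by $\mathbb{C}$ tends to remove the distinction. Eliashberg--Ogawa--Yoshiyasu \cite{EOY} show that the product of a Liouville manifold with $\mathbb{C}$ is symplectomorphic to a Weinstein manifold as soon as its Morse type allows, and Breen--Christian \cite{BC} show that torus bundle domains become Weinstein up to homotopy after stabilization. Theorem \ref{Thm:Main}(2) says that cotangent bundles behave in the opposite way.

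The possibility of detecting non-Weinstein manifolds through a failure of generation in the wrapped Fukaya category was pointed out by Ganatra--Pardon--Shende \cite{GPS}. The closest Floer-theoretic work is that of Cieliebak--Lazarev--Massoni--Moreno \cite{CLMM}. They show that, in the Liouville domain of an Anosov flow, the Lagrangian cylinders over closed orbits fail Abouzaid's generation criterion. Those domains have the homotopy type of a closed $3$-manifold. Hozoori \cite{Hozoori:Plugs} has proposed domains built from partially hyperbolic plugs as candidate counterexamples for Question \ref{Q:LW}.

Several of our ingredients are borrowed. The example uses Smale's DA map \cite{Smale} and the Franks--Williams excision of its repelling orbit \cite{FW}. It is thickened to a Liouville domain in Mitsumatsu's way; compare \cite{Hozoori:Regularity}, where DA flows appear, and the normal form in \cite{DR}. What we add is to complete the flow by a Lagrangian torus of zeros. Proposition \ref{Prop:NonVanishing} is a weak form of generation by cocores \cite{CDGG,GPS}, which we prove directly because we need local systems and cobordisms. The energy estimates for continuation maps go back to Chekanov \cite{Chekanov}, and the numbers $b_{a}$ below count long bars in the sense of Usher--Zhang \cite{UZ}.

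\subsection{Outline}\mbox{}

\textbf{Section \ref{Sec:Definitions}} fixes conventions for Floer homology and proves an algebraic lemma.

\textbf{Section \ref{Sec:Example}} constructs the domain of Theorem \ref{Thm:Example}.

\textbf{Section \ref{Sec:Vanishing}} shows that a spiral forces certain Floer homology groups to vanish.

\textbf{Section \ref{Sec:Weinstein}} shows that they cannot all vanish in a Weinstein cobordism, which proves Theorem \ref{Thm:Obstruction}.

\textbf{Section \ref{Sec:Applications}} contains the proofs of Theorem \ref{Thm:Main} and its corollaries.

\section{Notation and definitions}\label{Sec:Definitions}

\subsection{Floer homology}\label{Sec:Floer}

Let $(\Yhat,\lambda)$ be the completion of a Liouville domain. A Lagrangian $L\subset\Yhat$ is \emph{admissible} if it is properly embedded and exact, and $\lambda|_{TL}$ has compact support. Adding the differential of a compactly supported function to $\lambda$ does not affect this notion. All almost complex structures are compatible with $d\lambda$ and cylindrical at infinity.

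Let $Q$ be a closed exact Lagrangian with an infinite cyclic cover $\Qbar$, and let $\K=\Ftwo(\gamma)$ be the field of rational functions. The cover defines a rank one local system of $\K$-vector spaces on $Q$. We write $HF(L,Q;\K)$ for the ordinary, ungraded Floer homology with these coefficients. It is invariant under compactly supported Hamiltonian isotopies of $L$ and $Q$.

We use the usual transversality, compactness and gluing theorems for Floer strips and continuation maps \cite{Floer,FHS,Seidel}. We also apply them when one boundary condition is a Lagrangian immersion and the boundary of the strip comes with a lift to its domain. The proofs are unchanged once one has gradient bounds and knows that the lifts stay in a compact set. We will check both points.

Two further facts are needed.
\be
\item[(F1)] If $Q'$ is Hamiltonian isotopic to $Q$ and carries the transported local system, then the Floer homology of $Q'$ and $Q$ is $H_{*}(Q;\K)$ with untwisted coefficients. In particular it is non-zero \cite{Floer,Seidel}.
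\item[(F2)] If $X\subset\Yhat$ is a Liouville subdomain and $J$ is cylindrical near $\partial X$, then a compact connected $J$-holomorphic curve whose non-empty boundary lies in $\Int X$ is contained in $X$ \cite[Lemma 7.2]{AS}.
\ee

\subsection{Counting long bars}\label{Sec:Bars}

Let $\Lambda$ be the Novikov ring of series $\sum a_{i}U^{e_{i}}$ with $a_{i}\in\Ftwo$ and $0\leq e_{i}\rightarrow\infty$. It is a valuation ring, whose maximal ideal we call $\mathfrak{m}$. For a finite matrix $d$ over $\Lambda$, let $\rk_{a}(d)$ be the number of entries $U^{e}$ with $e\leq a$ in its Smith normal form. This number is non-decreasing in $a$, and is at most the rank of $d$ over the fraction field. It depends only on $d$ modulo $U^{E}$ for any $E>a$. Deleting a row or a column changes it by at most one.

For a finitely generated free $\Lambda$-module $C$ with an endomorphism $d$, put
\begin{equation*}
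b_{a}(C)=\rank C-2\rk_{a}(d).
\end{equation*}

\begin{lemma}\label{Lemma:Stability}
Let $0<\epsilon<a<E$, and let $(C,d)$ and $(C',d')$ satisfy $d^{2}\equiv 0$ and $(d')^{2}\equiv 0$ modulo $U^{2E}$. Suppose that, modulo $U^{E}$, there are chain maps $\Phi:C\rightarrow C'$ and $\Psi:C'\rightarrow C$ with $\Psi\Phi$ chain homotopic to $U^{\epsilon}\Id$. Then $b_{a}(C)\leq b_{a-\epsilon}(C')$.
\end{lemma}

\begin{proof}
We claim that $C/U^{E}C$ is a direct sum of rank two blocks $x\mapsto U^{e}y$ with $e<E$ and of a summand with zero differential. If $d\not\equiv 0$ modulo $U^{E}$, write $d=U^{e}d_{1}$ with $e<E$ and $d_{1}\not\equiv 0$ modulo $\mathfrak{m}$. Then $d_{1}^{2}\equiv 0$ modulo $U^{2E-2e}$. Choose $x$ such that $y=d_{1}x$ is non-zero modulo $\mathfrak{m}$. Since $d_{1}y\equiv 0$, the vectors $x$ and $y$ are independent modulo $\mathfrak{m}$, so there is a linear form $\xi$ with $\xi(x)=0$ and $\xi(y)=1$. Then
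\begin{equation*}
C=\langle x,y\rangle\oplus C_{1},\qquad C_{1}=\ker\xi\cap\ker(\xi d_{1}).
\end{equation*}
Both $dy$ and the off-diagonal blocks of $d$ are divisible by $U^{2E-e}$. Hence the diagonal block on $C_{1}$ again squares to zero modulo $U^{2E}$, and the claim follows by induction.

Let $H$ be the homology of $C/U^{E}C$. Each block contributes $(\Lambda/U^{e})^{2}$ to $H$, and each remaining generator contributes $\Lambda/U^{E}$. So $b_{a}(C)$ is the minimal number of generators of $U^{a}H$. The same description applies to $C'$ and its homology $H'$. Now
\begin{equation*}
U^{a}H=U^{a-\epsilon}\Psi\Phi(H)\subset\Psi(U^{a-\epsilon}H').
\end{equation*}
Over a valuation ring, a finitely generated submodule of a module with $b$ generators can be generated by $b$ elements. The lemma follows.
\end{proof}

\section{A Lagrangian spiral in dimension four}\label{Sec:Example}

This section proves Theorem \ref{Thm:Example}.

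\step{Step 1: The DA map.} Let $\torus=\R^{2}/\mathbb{Z}^{2}$, and let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with larger eigenvalue $\mu=(3+\sqrt{5})/2>2$. Use linear coordinates in which $A(x,y)=(\mu^{-1}x,\mu y)$. Choose a function $\chi:\R\rightarrow[0,1]$ with small support, equal to $1$ near $0$, such that $-\frac{1}{10}\leq x\chi'(x)\leq 0$. Define $g:\torus\rightarrow\torus$ to be $A$ away from the origin, and
\begin{equation*}
g(x,y)=\big(\mu^{-1}x+(2-\mu^{-1})\,x\,\chi(x)\chi(y),\ \mu y\big)
\end{equation*}
near the origin. Then
\begin{equation*}
g^{*}dy=\mu\,dy,\qquad g_{*}\partial_{x}=\Delta\,\partial_{x}\quad\text{with}\quad 0<\Delta\leq 2.
\end{equation*}
So $g$ is a diffeomorphism, and it is isotopic to $A$ relative to the origin. Near the origin it is the linear expansion $g_{0}(x,y)=(2x,\mu y)$.

\step{Step 2: The $3$-manifold.} Define
\begin{align*}
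N_{1}&=\big(\torus\times(0,\infty)\big)\big/\,(q,h)\sim(g(q),h/\mu),\\
N_{2}&=\big((\R^{2}\setminus 0)\times\R\big)\big/\,(q,h)\sim(g_{0}(q),h/\mu).
\end{align*}
The first is a mapping torus of $g$, and contains the circle $O=\{q=0\}$. The second is a line bundle over the torus $Q=(\R^{2}\setminus 0)/g_{0}$, which we identify with $\{h=0\}$.

Define $\varrho:\R^{2}\setminus 0\rightarrow(0,\infty)$ by $\varrho(2^{t}x,\mu^{t}y)=\mu^{t}$ for $x^{2}+y^{2}=1$. Then $m=h\varrho(q)$ is well defined on $N_{2}$, and identifies it with $Q\times\R$. Fix a small $\epsilon>0$. Using representatives with $1\leq h\leq\mu$, we identify $\{0<m<\epsilon\}\subset N_{2}$ with a punctured tubular neighborhood of $O$ in $N_{1}$. Let
\begin{equation*}
N=(N_{1}\setminus O)\cup\{-\epsilon\leq m<\epsilon\}.
\end{equation*}
This compact manifold is diffeomorphic to the complement of an open tubular neighborhood of $O$ in $N_{1}$, which is the figure-eight knot exterior.

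The manifold $N$ is covered by charts $(x,y,h)$. Their transition maps preserve
\begin{equation*}
\alpha=h\,dy,\qquad V=h\,\partial_{h},
\end{equation*}
and the oriented line field spanned by $\partial_{x}$. On $N_{2}$ we have $V=m\partial_{m}$. So $V$ vanishes on $Q$ and points out of $\partial N=\{m=-\epsilon\}$.

\step{Step 3: A metric on the line field.} We claim that the line field has a metric, written $|\partial_{x}|=e^{\eta}$ in each chart, such that
\begin{equation*}
h\,\partial_{h}\eta<1.
\end{equation*}
A metric over $N_{1}$ is the same as a function satisfying
\begin{equation*}
\eta(q,h)=\eta(g(q),h/\mu)+\log\Delta(q).
\end{equation*}
Since $\mu>2$, there is a function $\zeta$ on $[0,\log\mu]$, equal to $0$ and $1$ near the respective endpoints, with $0\leq\zeta'<1/\log 2$. For $1\leq h\leq\mu$ put $\eta_{1}=\zeta(\log h)\log\Delta(q)$. This defines a metric over $N_{1}$ which satisfies the inequality.

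Over $N_{2}$, the function $\eta_{2}=-\frac{\log 2}{\log\mu}\log\varrho(q)-C$ obeys the corresponding rule with $\Delta=2$, and $\partial_{h}\eta_{2}=0$. The difference $\eta_{2}-\eta_{1}$ is a function on $\{0<m<\epsilon\}$ which tends to $+\infty$ as $m\rightarrow 0$. If the constant $C$ is large, it is less than $-1$ for $m\geq\epsilon/2$. A regularized maximum of $\eta_{1}$ and $\eta_{2}$ therefore defines a metric over all of $N$. Its derivative is a convex combination of the derivatives of $\eta_{1}$ and $\eta_{2}$, which proves the claim.

\step{Step 4: The Liouville form.} Patch the local forms $e^{\eta}dx$ with a partition of unity. The result is a $1$-form $\kappa$ on $N$ which in each chart reads $\kappa=e^{\eta}dx+\vartheta\,dy$ for some function $\vartheta$. On $N\times[-w_{0},w_{0}]$, with second coordinate $w$, set
\begin{equation*}
\lambda=\alpha+w\kappa=p_{x}\,dx+p_{y}\,dy,\qquad p_{x}=we^{\eta},\quad p_{y}=h+w\vartheta.
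\end{equation*}
For small $w_{0}$, the functions $(x,y,p_{x},p_{y})$ are local coordinates. So $d\lambda$ is symplectic and $Z=p_{x}\partial_{p_{x}}+p_{y}\partial_{p_{y}}$. Along $w=0$ we have $Z=V$, and
\begin{equation*}
Z(w)=w\big(1-Z(\eta)\big)=w\big(1-h\,\partial_{h}\eta+O(w)\big).
\end{equation*}
After decreasing $w_{0}$, the field $Z$ points out of every face of $N\times[-w_{0},w_{0}]$. Rounding the corners gives a Liouville domain $(X,\lambda)$. We regard $N$ as $\{w=0\}$. Then $Q$ is a Lagrangian torus on which $Z$ vanishes.

\step{Step 5: The spiral.} Let $F=\torus\setminus 0$ and $\iota(q)=[q,1]\in N_{1}\setminus O$. Then
\begin{equation*}
\iota_{s}(q)=[q,e^{-s}],\qquad \iota_{s}^{*}\lambda=e^{-s}dy.
\end{equation*}
In particular $\iota$ is Lagrangian. Put $\Qbar=\R^{2}\setminus 0$, $\gamma=g_{0}^{-1}$ and $\Qbar_{+}=\{\varrho\leq\epsilon/2\}$, and view $\Qbar_{+}$ as a neighborhood of the puncture of $F$. There $dy$ is exact, and in $N_{2}$ we have
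\begin{equation*}
\iota(\gamma^{j}q)=[q,\mu^{-j}]\longrightarrow[q,0].
\end{equation*}
This is (S1). Since $[q,\mu^{-1}]=[g^{-1}(q),1]$, condition (S2) holds with $T=\log\mu$ and $\phi=g^{-1}$.

The transition maps of $N$ multiply $dy$ by powers of $\mu$. So on an infinite cyclic cover of $N$ the function $h$ and the closed, nowhere zero form $dy$ are globally defined, and $\iota_{s}$ lifts to $\{h=e^{-s}\}$. Let $\overline{X}$ be the corresponding cover of $X$, and let $\sigma_{s}$ be the pullback of $e^{-s}dy$. Along the lift, $\sigma_{s}=\alpha$ is bounded. Moreover $\log|\sigma_{s}|$ is Lipschitz, because its differential descends to the compact manifold $X$. This gives (S3) and completes the proof of Theorem \ref{Thm:Example}.

\section{Floer homology in the presence of a spiral}\label{Sec:Vanishing}

The purpose of this section is to prove the following.

\begin{prop}\label{Prop:Vanishing}
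Let $X$ be a Liouville subdomain of the completion $(\Yhat,\lambda)$ of a Liouville domain, and let $(Q,\Qbar,\iota)$ be a spiral in $X$. Then $HF(L,Q;\K)=0$ for every admissible Lagrangian $L\subset\Yhat$.
\end{prop}

We suppose throughout that $r=\dim_{\K}HF(L,Q;\K)$ is positive, and derive a contradiction.

\subsection{Strips and levels}

Let $S$ be the set of rational multiples of $T$ in $[0,T]$. After a compactly supported Hamiltonian isotopy, $L$ is transverse to $Q$ and to $\iota_{s}$ for all $s\in S$. Let $f$ be a primitive of $\lambda|_{TL}$. It is bounded.

For a family $J=(J_{t})_{0\leq t\leq 1}$ of almost complex structures, a \emph{strip} for $(L,\iota_{s},J)$ is a pair of maps $u:\R\times[0,1]\rightarrow\Yhat$ and $\ell:\R\rightarrow F$, with $u$ of finite area, such that
\begin{equation}\label{Eq:Strip}
\partial_{\rho}u+J_{t}\partial_{t}u=0,\qquad u(\rho,0)\in L,\qquad u(\rho,1)=\iota_{s}(\ell(\rho)).
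\end{equation}
The points of $\iota_{s}^{-1}(L)\subset F$ are called \emph{generators}. A strip runs from the generator $\ell(-\infty)$ to the generator $\ell(+\infty)$. We use the same terms with $\pi:\Qbar\rightarrow Q$ in place of $\iota_{s}$.

Choose $J_{1}$ to be cylindrical on a collar of $\partial X$. Perturbing $J_{t}$ for $0<t<1$, we make all strips for $\pi$ and for $\iota_{s}$, $s\in S$, regular.

Let $\overline{x}_{1},\dots,\overline{x}_{\nu}\in\Qbar$ be lifts of the points of $L\cap Q$. Counting strips of index one for $\pi$ gives a complex $(P,d_{P})$ over $\Ftwo[\gamma^{\pm 1}]$ with basis $\overline{x}_{1},\dots,\overline{x}_{\nu}$. The homology of $P\otimes\K$ is $HF(L,Q;\K)$. Say that $\gamma^{j}\overline{x}_{i}$ has \emph{level} $j$.

Up to $\gamma$ and reparametrization there are finitely many strips of index one for $\pi$. Since $\lambda|_{TQ}=0$, the value of $f$ at the end of such a strip is larger than at its beginning. Choosing the lifts $\overline{x}_{i}$ in order of increasing $f$, we can therefore arrange that
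\begin{equation}\label{Eq:NoRaise}
\text{no strip of index one for }\pi\text{ raises the level.}
\end{equation}

As $Z$ vanishes on $Q$, condition (S1) gives $\iota_{s}\circ\gamma^{j}\rightarrow\pi$ uniformly for $s\in[0,T]$. Choose neighborhoods $O_{i}$ of the $\overline{x}_{i}$ which are small enough that the sets $\gamma^{j}O_{i}$ have disjoint closures. There is $j_{0}>0$ such that, for $j\geq j_{0}$ and all $s\in[0,T]$, the set $\gamma^{j}O_{i}\subset F$ contains exactly one generator $x_{i,j}$. We give $x_{i,j}$ level $j$. All other generators lie in a fixed compact set, and we give them level $0$. For $s\in S$ there are finitely many of these.

\subsection{Continuation data}\label{Sec:Data}

For small $\delta\geq 0$, let
\begin{equation*}
L_{\delta}=Z^{-\delta}(L),\qquad J^{\delta}=(Z^{-\delta})_{*}J,\qquad f_{\delta}=e^{-\delta}f\circ Z^{\delta}.
\end{equation*}
Then $f_{\delta}$ is a primitive of $\lambda$ on $L_{\delta}$. The pair $(L_{\delta},J^{\delta})$ agrees with $(L,J)$ at infinity, and $J^{\delta}_{1}=J_{1}$ near $\partial X$. For $s\in[\delta,T]$, the map $Z^{-\delta}$ takes strips for $(L,\iota_{s-\delta},J)$ bijectively to strips for $(L_{\delta},\iota_{s},J^{\delta})$, multiplying their areas by $e^{-\delta}$. The two problems have the same generators, and we give these the same levels.

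To compare $(L,J)$ with $(L_{\delta},J^{\delta})$, we replace $(L,J)$ in Equation \eqref{Eq:Strip} by the $\rho$-dependent pair $(L_{\delta\chi(\rho)},J^{\delta\chi(\rho)})$. Three kinds of functions $\chi:\R\rightarrow[0,1]$ are used:
\be
\item a fixed monotone function going from $0$ to $1$ on $[-1,1]$;
\item its reflection, going from $1$ to $0$;
\item the usual one-parameter family of functions which rise and then fall, beginning with $\chi=0$ and ending with concatenations of (1) and (2) separated by a long neck.
\ee
We perturb the exact Lagrangian isotopies and the almost complex structures generically, by amounts that are small compared with $\delta$, to achieve transversality. The perturbations fix the asymptotic data, the data at infinity in $\Yhat$, and $J_{1}$ near $\partial X$.

We refer to all these choices, together with the constant data $(L,J)$ and $(L_{\delta},J^{\delta})$, as \emph{$\delta$-data}. They depend on $\rho$ only in at most two intervals of bounded length. As $\delta\rightarrow 0$ they converge to $(L,J)$ in $C^{\infty}$, uniformly in $\rho$.

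For a solution $(u,\ell)$ from $x$ to $x'$, let $f_{-}$ and $f_{+}$ be the primitives on the Lagrangians at $\rho=-\infty$ and $\rho=+\infty$. Define
\begin{equation*}
\wt(u)=f_{+}(\iota_{s}x')-f_{-}(\iota_{s}x)-\int_{\ell}\iota_{s}^{*}\lambda.
\end{equation*}
This quantity is locally constant on moduli spaces and is additive under breaking. For constant data it is the area. Before perturbation, we can write $u(\rho,0)=Z^{-\delta\chi(\rho)}(y(\rho))$ with $y(\rho)\in L$, and then
\begin{equation*}
\lambda\big(\partial_{\rho}u(\rho,0)\big)=e^{-\delta\chi(\rho)}\tfrac{d}{d\rho}f(y(\rho)).
\end{equation*}
Put $c=\max|f|+1$. Stokes' theorem and an integration by parts give
\begin{equation}\label{Eq:Weight}
|\area(u)-\wt(u)|\leq
\begin{cases}
c\delta&\text{in cases (1) and (2)},\\
2c\delta&\text{in case (3)}.
\end{cases}
\end{equation}

\subsection{Compactness}

By the maximum principle, all solutions lie in a fixed compact subset of $\Yhat$. We give $F$ the metric pulled back by $\iota$, which is complete by (S1).

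\begin{lemma}\label{Lemma:NoDisks}
Let $v$ be a $J_{1}$-holomorphic map from the closed upper half-plane to $\Yhat$, of finite area, whose boundary is $\iota_{s}\circ\ell$ for a path $\ell$ in $F$. Then $v$ is constant.
\end{lemma}

\begin{proof}
By finiteness of area, there are half-disks $D_{i}$ exhausting the half-plane whose semicircular arcs $c_{i}$ have images of length tending to zero. The closure of $\iota_{s}(F)$ is a compact subset of $\Int X$, so $v(\partial D_{i})\subset\Int X$ for large $i$. By (F2), $v$ takes values in $X$.

Lift $v$ to $\overline{X}$ so that its boundary is $\overline{\iota}_{s}\circ\ell$. The form $\lambda-\sigma_{s}$ is a primitive of the symplectic form which vanishes along this boundary. Hence the area of $v|_{D_{i}}$ is the integral of $\lambda-\sigma_{s}$ over the image of $c_{i}$. By (S3), this tends to zero.
\end{proof}

\begin{lemma}\label{Lemma:Compactness}
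For each $E>0$ there are $\delta_{0},R>0$ and a compact set $K\subset F$ with the following property. Let $\delta\leq\delta_{0}$ and $s\in[\delta,T]$, and let $(u,\ell)$ be a solution for $\delta$-data with area at most $E$. Then $|du|\leq R$, and $\ell(\R)$ either lies in $K$ or has diameter at most $R$.
\end{lemma}

\begin{proof}
Suppose that the gradient is unbounded along a sequence of solutions with $\delta\rightarrow 0$. Rescaling gives a non-constant holomorphic plane or half-plane of finite area. A plane, or a half-plane with boundary on $L$, is excluded by exactness. Otherwise the blow-up occurs along $t=1$. If the corresponding points of $F$ stay in a compact set, the limit contradicts Lemma \ref{Lemma:NoDisks}. If they go to infinity, then by (S1) the limit has boundary on $Q$, which is again excluded by exactness. So $du$ is bounded, and so is the speed of $\ell$.

Next, there are $\hbar>0$ and a compact set $K_{0}\subset F$ such that the following holds for small $\delta$. Suppose that the data are constant over $[\rho-1,\rho+1]$, that $u$ has area less than $\hbar$ there, and that $\ell(\rho)\notin K_{0}$. Then $\ell(\rho)$ lies in one of the sets $\gamma^{j}O_{i}$. Indeed, by elliptic estimates $u(\rho,\ast)$ is a very short path. It joins a point close to $L$ to a point close to $\pi(\ell(\rho))\in Q$. Hence $\pi(\ell(\rho))$ is close to $L\cap Q$.

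The values of $\rho$ at which one of the first two hypotheses fails are covered by a bounded number of unit intervals. On each of them $\ell$ moves a bounded distance. Between them, as long as $\ell$ avoids $K_{0}$, it stays in a single set $\gamma^{j}O_{i}$. So every subarc of $\ell$ which avoids $K_{0}$ has uniformly bounded diameter. We take $K$ to be a sufficiently large neighborhood of $K_{0}$.
\end{proof}

\begin{lemma}\label{Lemma:Levels}
For each $E>0$ there are $\delta_{1}>0$ and $k_{0}\geq j_{0}$ with the following property. Let $\delta\leq\delta_{1}$ and $s\in[\delta,T]$. If a solution for $\delta$-data has area at most $E$ and Fredholm index at most one, and ends at a generator of level $j>k_{0}$, then it begins at a generator of level at least $j$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(u_{i},\ell_{i})$ with $\delta_{i}\rightarrow 0$ which end at levels $j_{i}\rightarrow\infty$. By Lemma \ref{Lemma:Compactness}, the $u_{i}$ have bounded gradient and the paths $\gamma^{-j_{i}}\circ\ell_{i}$ stay in a compact subset of $\Qbar$. On this subset the boundary conditions $\iota_{s_{i}}\circ\gamma^{j_{i}}$ converge to $\pi$. So a subsequence converges to a possibly broken strip for $(L,\pi,J)$, of total index at most one. By regularity, the limit is either constant or a single strip of index one. By \eqref{Eq:NoRaise} it does not raise the level, and hence neither does $(u_{i},\ell_{i})$ for large $i$. This is a contradiction.
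\end{proof}

\subsection{Proof of Proposition \ref{Prop:Vanishing}}

For $s\in S$, let $C(s)$ be the free $\Lambda$-module on the generators of $(L,\iota_{s})$. Define the matrix coefficients of $d$ by summing $U^{\area(u)}$ over strips of index one, up to reparametrization. By Lemma \ref{Lemma:Compactness} with $\delta=0$, only finitely many such strips of bounded area begin at a given generator. The lemma also excludes bubbling, so $d^{2}=0$ modulo every power of $U$.

Let $C_{k}(s)$ be the span of the finitely many generators of level at most $k$, equipped with the corresponding square block of $d$. Put
\begin{equation*}
a=4c,\qquad E=5c.
\end{equation*}

\step{Step 1: The numbers $b_{a}(C_{k}(0))$ are bounded above.} Apply Lemmas \ref{Lemma:Compactness} and \ref{Lemma:Levels} with area bound $2E$. Fix $0<\delta\leq\min(1,\delta_{0},\delta_{1})$ such that $T/\delta$ is an integer, and let $s\in\{\delta,2\delta,\dots,T\}$. Define $C'(s)$ and $C'_{k}(s)$ as above, using $(L_{\delta},\iota_{s},J^{\delta})$. By the rescaling of areas in Section \ref{Sec:Data},
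\begin{equation}\label{Eq:Scaling}
b_{a'}(C'_{k}(s))=b_{e^{\delta}a'}(C_{k}(s-\delta))\quad\text{for all }a'>0.
\end{equation}

Count the solutions of index zero for data of kinds (1) and (2), with weights $U^{\wt(u)+c\delta}$. Count the solutions of index $-1$ in the family of kind (3), with weights $U^{\wt(u)+2c\delta}$. By \eqref{Eq:Weight}, each exponent is at least the area of the solution. So modulo $U^{2E}$ only solutions of area at most $2E$ occur, and Lemma \ref{Lemma:Compactness} applies to them. The usual description of the ends of one-dimensional moduli spaces gives, modulo $U^{2E}$, chain maps $\Phi:C(s)\rightarrow C'(s)$ and $\Psi:C'(s)\rightarrow C(s)$ and a map $H$ with
\begin{equation*}
\Psi\Phi+U^{2c\delta}\Id=dH+Hd.
\end{equation*}

Let $k\geq k_{0}$. By Lemma \ref{Lemma:Levels}, both differentials and the maps $\Phi,\Psi,H$ preserve the spans of the generators of level at most $k$, modulo $U^{2E}$. So the relations above hold for $C_{k}(s)$ and $C'_{k}(s)$. Lemma \ref{Lemma:Stability} and Equation \eqref{Eq:Scaling} give
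\begin{equation*}
b_{a}(C_{k}(s))\leq b_{a-2c\delta}(C'_{k}(s))=b_{e^{\delta}(a-2c\delta)}(C_{k}(s-\delta))\leq b_{a}(C_{k}(s-\delta)).
\end{equation*}
The last inequality holds because $e^{\delta}(2-\delta)\geq 2$ for $0\leq\delta\leq 1$. Iterating, we obtain $b_{a}(C_{k}(T))\leq b_{a}(C_{k}(0))$.

Now we use (S2). The map $(u,\ell)\mapsto(u,\phi\circ\ell)$ identifies strips for $\iota_{T}$ with strips for $\iota_{0}$, and preserves areas. It sends $x_{i,j}$ to $x_{i,j+1}$. Hence $C_{k}(T)\cong C_{k+1}(0)$, and
\begin{equation}\label{Eq:Bounded}
b_{a}(C_{k+1}(0))\leq b_{a}(C_{k}(0))\quad\text{for all }k\geq k_{0}.
\end{equation}

\step{Step 2: The numbers $b_{a}(C_{k}(0))$ grow linearly.} Take $s=0$ and $\delta=0$. Each of the finitely many strips of index one for $\pi$ is regular. By the implicit function theorem, for large $j$ there is a unique nearby strip with boundary condition $\iota\circ\gamma^{j}$. The compactness argument of Lemma \ref{Lemma:Levels} shows that all strips of index one and area at most $E$ which end at a sufficiently high level arise in this way. Their boundaries lie in $\Qbar_{+}$, where $\iota^{*}\lambda$ has a primitive $f_{F}$. So the area of such a strip from $x$ to $x'$ is $\mathcal{A}(x')-\mathcal{A}(x)$, where $\mathcal{A}=f\circ\iota-f_{F}$.

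Thus there is $k_{1}$ such that, for $j,j'\geq k_{1}$,
\begin{equation*}
\langle dx_{i,j},x_{i',j'}\rangle\equiv U^{\mathcal{A}(x_{i',j'})-\mathcal{A}(x_{i,j})}\,\langle d_{P}\gamma^{j}\overline{x}_{i},\gamma^{j'}\overline{x}_{i'}\rangle\pmod{U^{E}}.
\end{equation*}
Restrict to levels in $[k_{1},k]$. Over the fraction field of $\Lambda$, the matrix on the right is conjugate, by a diagonal matrix, to the corresponding block of $d_{P}$.

The image of $d_{P}$ is a free $\Ftwo[\gamma^{\pm 1}]$-module of rank $(\nu-r)/2$. The images of the generators with levels in $[k_{1},k]$ lie in the $\Ftwo$-span of $k+O(1)$ translates of a basis of this module. So the block has rank at most $k(\nu-r)/2+O(1)$. It is obtained from the matrix of $C_{k}(0)$ by deleting a bounded number of rows and columns, and $\rank C_{k}(0)=k\nu+O(1)$. The properties of $\rk_{a}$ in Section \ref{Sec:Bars} now give
\begin{equation*}
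b_{a}(C_{k}(0))\geq k\nu-k(\nu-r)-O(1)=kr-O(1).
\end{equation*}
As $r>0$, this contradicts \eqref{Eq:Bounded}. The proof of Proposition \ref{Prop:Vanishing} is complete.

\section{Closed Lagrangians in Weinstein cobordisms}\label{Sec:Weinstein}

Call a $2d$-dimensional Weinstein cobordism \emph{standard} if it is obtained from one without critical points of index $d$ by simultaneously attaching $d$-handles, each modeled on
\begin{equation*}
\lambda=2p\cdot dq+q\cdot dp,\qquad Z=2p\cdot\partial_{p}-q\cdot\partial_{q},\qquad (q,p)\in\R^{d}\times\R^{d}.
\end{equation*}
Every Weinstein cobordism is homotopic to a standard one \cite[Chapter 12]{CE}. A flow line which passes through a point of such a handle with $p\neq 0$ leaves through the convex boundary.

Let $W$ be standard, and let $Y_{0}$ be a Liouville domain, possibly empty, which fills its concave boundary. Gluing gives a Liouville domain $Y$ with $\Yhat=\widehat{W}\cup\Skel(Y_{0})$. Here the \emph{skeleton} of a Liouville domain is the set of points whose forward orbit is bounded in the completion.

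\begin{prop}\label{Prop:NonVanishing}
For every closed exact Lagrangian $Q\subset\widehat{W}$ with an infinite cyclic cover, there is an admissible Lagrangian $L\subset\Yhat$ such that $HF(L,Q;\K)\neq 0$.
\end{prop}

\begin{proof}
We use the Liouville flow to stretch a copy of $Q$ into a union of cocores.

\step{Step 1: General position.} The compact set $\Skel(Y)$ is the union of $\Skel(Y_{0})$ and the stable manifolds of the critical points in $W$. A small generic Hamiltonian perturbation $Q'$ of $Q$ misses $\Skel(Y_{0})$ and the stable manifolds of dimension less than $d$, and is transverse to the others. Near a point of a $d$-dimensional stable manifold, the skeleton coincides with that manifold. So $Q'\cap\Skel(Y)$ is finite.

Choose $\epsilon>0$ so that each $d$-handle contains the box $\{|q|\leq\epsilon,\ |p|\leq\epsilon\}$. The Liouville flow moves a closed exact Lagrangian by a Hamiltonian isotopy. Flowing $Q'$ forward, we may assume that the intersection points have the form $(q_{j},0)$ with $|q_{j}|<\epsilon/2$, in the various handles. Near each of them $Q'$ is a graph $q=q_{j}+\nabla G_{j}(p)$ with $G_{j}=O(|p|^{2})$. Cutting off $G_{j}$ near $p=0$ is a Hamiltonian isotopy which creates no new intersections with the skeleton. After it, $Q'$ contains a small disk $B_{j}\subset\{q=q_{j}\}$ around each intersection point.

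\step{Step 2: Making the disks invariant.} Let $v(q)=\chi(|q|)q$, where $\chi$ is non-decreasing, vanishes on $[0,\epsilon/2]$, and equals $1$ near $[\epsilon,\infty)$. The matrix $Dv$ is symmetric and positive semi-definite. Let $\zeta(p)\in[0,1]$ equal $1$ near $0$ and be supported in $|p|<\epsilon$. In each box, replace $\lambda$ by
\begin{equation*}
\lambda'=\lambda+d\big(\zeta(p)\;p\cdot(v(q)-q)\big).
\end{equation*}
The new Liouville field $Z'$ agrees with $Z$ near the boundary of the box. Along its flow
\begin{equation*}
\dot{p}=2p+\zeta(p)(Dv-I)p,\qquad\text{so that}\qquad p\cdot\dot{p}\geq|p|^{2}.
\end{equation*}
Thus a flow line in the box with $p\neq 0$ leaves through $|p|=\epsilon$ and goes to infinity. On $\{p=0\}$ we have $\dot{q}=-v(q)$. Hence the skeleton is unchanged.

After shrinking the $B_{j}$, we have $Z'=p\cdot\partial_{p}$ along them. The sets $D_{j}=\bigcup_{s}(Z')^{s}(B_{j})$ are therefore disjoint, properly embedded Lagrangian planes on which $\lambda'$ vanishes. In particular they are admissible. Let $D$ be their union and let $Q_{s}=(Z')^{s}(Q')$. The complement of the open disks $B_{j}$ in $Q'$ is compact and misses the skeleton, so it flows uniformly to infinity. Hence for every compact set $K\subset\Yhat$,
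\begin{equation*}
Q_{s}\cap K=D\cap K\quad\text{for all large }s.
\end{equation*}
Moreover $\lambda'$ has a primitive on $Q_{s}$ which equals $e^{s}c_{j}$ on $D_{j}\cap K$, where the constants $c_{j}$ do not depend on $s$.

\step{Step 3: The action filtration.} Perturb $Q$ to be transverse to $D$, and let $E$ be the oscillation of a primitive of $\lambda'$ on $Q$. Choose $J$ which is regular for $(D,Q)$ and for $(Q_{s},Q)$, for all large integers $s$.

On the cylindrical end, with coordinate $t$, both $J$ and $D$ are invariant under $Z'$. By the monotonicity lemma and rescaling, a holomorphic curve with boundary on $D$ which crosses the shell $t_{0}\leq t\leq t_{0}+1$ has area at least a constant times $e^{t_{0}}$. So we may choose $K$ so large that, once $Q_{s}\cap K=D\cap K$, every strip of area at most $E$ for $(D,Q)$ or for $(Q_{s},Q)$ lies in the interior of $K$.

Give $Q_{s}$ the transported local system, which is trivial on each $D_{j}\cap K$. For large $s$, the generators of the Floer complex of $(Q_{s},Q)$ are the points of $D\cap Q$, and the action filters this complex by the values $c_{j}$. A strip between generators with the same value has area at most $E$. It therefore lies in $K$ and has boundary on a single $D_{j}$. Conversely, every strip for $(D_{j},Q)$ has area at most $E$, and so is a strip for $(Q_{s},Q)$. The associated graded complex thus has homology $\bigoplus_{j}HF(D_{j},Q;\K)$. By (F1) the total homology is non-zero, so one of these summands is non-zero.
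\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Obstruction}]
Suppose that a Liouville domain $X$ with a spiral $(Q,\Qbar,\iota)$ embeds exactly into such a cobordism $W$. By Section \ref{Sec:Preliminaries} we may assume that $W$ is standard. Proposition \ref{Prop:NonVanishing} gives an admissible $L\subset\Yhat$ with $HF(L,Q;\K)\neq 0$. After adding the differential of a compactly supported function to the Liouville form, $X$ is a Liouville subdomain of $\Yhat$. This changes neither the admissibility of $L$ nor its Floer homology, so it contradicts Proposition \ref{Prop:Vanishing}.
\end{proof}

\section{Applications of Theorem \ref{Thm:Obstruction}}\label{Sec:Applications}

\subsection{Products and connect sum cobordisms}

\begin{lemma}\label{Lemma:Products}
If $\Sdom$ contains a spiral, then so do its images under the backward Liouville flow, its products with cotangent disk bundles $\disk^{*}B$ of closed manifolds, and the domains obtained from it by attaching Weinstein handles.
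\end{lemma}

\begin{proof}
The backward flow only rescales the Liouville form by a constant, and a handle attachment retains $\Sigma$ as a subdomain. For the product, we may assume that $B$ is connected. Multiply $Q$, $\Qbar$ and $F$ by the zero section. The Liouville field of $\disk^{*}B$ vanishes there, so (S1)--(S3) persist.
\end{proof}

\begin{prop}\label{Prop:Cobordism}
Let $\Sdom$ be a Liouville hypersurface in an exactly fillable contact manifold $\Mxi$, and let $(W,\lambda)$ be the cobordism of Theorem \ref{Thm:Avdek} formed from $\Sigma$ and a push-off. If $\Sdom$ contains a spiral, then $(W,\lambda)$ is not homotopic to a Weinstein cobordism.
\end{prop}

\begin{proof}
By Theorem \ref{Thm:Obstruction} and Lemma \ref{Lemma:Products}, it is enough to embed $\Sigma'\times\disk^{*}S^{1}$ exactly into $W$. Here $\Sigma'$ is an image of $\Sigma$ under the backward flow of its Liouville field $Z_{\beta}$, and the disk bundle may have any radius.

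The two hypersurfaces are slices $z=z_{1}$ and $z=z_{2}$ of a neighborhood $[-\epsilon,\epsilon]\times\Sigma$ on which $\alpha=dz+\beta$. Over this neighborhood, the negative end of $\widehat{W}$ has Liouville form $e^{t}(dz+\beta)$, with $t\leq 0$. The map $(t,z,x)\mapsto(r,z,Z_{\beta}^{t}(x))$, where $r=e^{t}$, turns this form into $r\,dz+\beta$.

For small $\epsilon'$ and $\Sigma'$, the handle of \cite[Section 4.1]{Avdek} contains $[-1,1]\times[-\epsilon',\epsilon']\times\Sigma'$ with Liouville form $-\theta\,dz-2z\,d\theta+\beta$. Its ends $\theta=\pm 1$ are attached to $\{t=0\}$ near $z=z_{1}$ and $z=z_{2}$, by maps which are the identity on $\Sigma'$. The collars are identified using the Liouville flows, and these are product flows. So for each $r_{0}\in(0,\frac{1}{2})$ and all sufficiently small $\Sigma'$, the completion $\widehat{W}$ contains a product
\begin{equation*}
(C\times\Sigma',\ \lambda_{C}+\beta).
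\end{equation*}
The surface $C$ is the rectangle $[r_{0},1]\times[-\epsilon,\epsilon]$ with the band $[-1,1]\times[-\epsilon',\epsilon']$ attached.

Consider the loop in $C$ made of the core of the band, two segments $z=z_{j}$, and a segment $r=2r_{0}$. The integral of $\lambda_{C}$ over it is $\pm 2r_{0}(z_{2}-z_{1})$. Pushing the core sideways within the band changes the integral by any amount in a fixed interval around $0$. Taking $r_{0}$ small, we obtain a smooth embedded loop in $\Int C$ on which $\lambda_{C}$ is exact. A tubular neighborhood of this loop is an exactly embedded $\disk^{*}S^{1}$.
\end{proof}

\subsection{Contractible examples}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
By Theorem \ref{Thm:Obstruction}, Lemma \ref{Lemma:Products} and Proposition \ref{Prop:Cobordism}, parts (2) and (3) hold for any domain which contains a spiral. A page of the trivial open book on $\partial(\Sigma\times\disk^{2})$ supplies the example in (3). It remains to find such domains with the topology described in (1).

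Let $n=2$, and let $X\cong N\times[-1,1]$ be the domain of Theorem \ref{Thm:Example}. The manifold $N$ is a mapping torus of a one-holed torus $S_{0}$, with monodromy acting on homology by $A$. It is homotopy equivalent to the $2$-complex of the presentation
\begin{equation*}
\langle a,b,t\mid tat^{-1}=aba,\ tbt^{-1}=ba\rangle.
\end{equation*}
Setting $t=1$ gives $ba=1$ and $a=1$. So attaching a $2$-cell along $t$ gives a simply connected $2$-complex of Euler characteristic $1$, which is contractible.

The smooth manifold $X$ also has a Weinstein structure. To see this, apply Theorem \ref{Thm:Avdek} to two pages of $\partial(S_{0}\times\disk^{2})$, identified by an exact symplectic representative of the monodromy. This produces the $S_{0}$-bundle over the annulus with that monodromy, which is $N\times[-1,1]$. After reflecting the interval if necessary, the two structures induce the same orientation.

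Choose a knot in $\partial X$ which represents $t$. It has a Legendrian representative for each of the two contact structures. After stabilizing one of them, their contact framings agree. Attaching Weinstein $2$-handles along them gives two Liouville structures on the same oriented contractible manifold $\Sigma^{4}$. One contains a spiral and the other is Weinstein.

Now let $n\geq 3$. The domain $\Sigma^{4}\times\disk^{*}S^{n-2}$ contains a spiral. For a point $x\in\partial\Sigma^{4}$, the sphere $\{x\}\times S^{n-2}$ is isotropic in the boundary of the product. Its symplectic normal bundle is trivial, being the contact plane of $\partial\Sigma^{4}$ at $x$. Let $\Sigma$ be the result of attaching a Weinstein $(n-1)$-handle along this sphere. Then $\Sigma$ contains a spiral and is contractible. It has a smooth handle decomposition with indices at most $n$. The dual handles have index at least $n\geq 3$, so $\partial\Sigma$ is simply connected. By the $h$-cobordism theorem, $\Sigma$ is diffeomorphic to $\disk^{2n}$.
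\end{proof}

\begin{proof}[Proof of Corollaries \ref{Cor:EveryClass} and \ref{Cor:Euclidean}]
Let $\Sigma\cong\disk^{2n}$ be the domain just constructed, and join it to $P$ by a Weinstein $1$-handle. The result contains a spiral, so it satisfies parts (2) and (3) of Theorem \ref{Thm:Main}. It can be shrunk onto $P$ through embeddings, and this gives the required homotopy of non-degenerate $2$-forms.

The completion $\widehat{\Sigma}$ is diffeomorphic to $\R^{2n}$. A Weinstein manifold is exhausted by Weinstein domains. So a symplectic embedding of $\widehat{\Sigma}$ would restrict to an embedding of $\Sigma$ into one of these domains. That embedding is exact because $H^{1}(\Sigma;\R)=0$, which contradicts Theorem \ref{Thm:Main}(2).
\end{proof}

\end{document}
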